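\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{setup}{Setup}
\newtheorem*{problem}{Problem}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\pgl}{PGL}
\DeclareMathOperator{\psl}{PSL}
\DeclareMathOperator{\agl}{AGL}
\newcommand{\proj}{\mathbb{P}}

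\begin{document}
\title[Recognizing $\pgl_{n+1}$ in large rank]{Recognizing $\pgl_{n+1}$ via generic transitivity in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borovik and Cherlin conjectured that a transitive, generically $(n+2)$-transitive permutation group of finite Morley rank on a set of rank $n$ is $\pgl_{n+1}(F)$ acting on $\proj^n(F)$. We prove this for all sufficiently large $n$, with no further hypothesis. For every $n$, we remove the assumption of $2$-transitivity from the recognition theorem of Alt\i nel and Wiscons, and we bound the degree of generic transitivity by $12n+3$.
\end{abstract}
\maketitle

\section{Introduction}

Groups of finite Morley rank (fMr) carry a notion of dimension modelled on that of algebraic geometry. The Algebraicity Conjecture of Cherlin and Zilber predicts that the infinite simple ones are algebraic. This is a theorem for groups containing an infinite elementary abelian $2$-group \cite{ABC08}, and it is open in general. Borovik and Cherlin \cite{BC08} showed that a good deal can nevertheless be proved about permutation groups: the rank of a definably primitive group is bounded in terms of the rank of the set. Their bound is governed by the following invariant.

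\begin{definition}
A permutation group $(X,G)$ of fMr is \emph{generically $t$-transitive} if $G$ has an orbit on $X^t$ whose complement has smaller rank than $X^t$. Tuples in that orbit are in \emph{general position}, and the largest such $t$ is the \emph{degree of generic transitivity}. Let $n=\rk X\ge1$. Following \cite{AW17}, we call $(X,G)$ \emph{extremal} if it is transitive and generically $(n+2)$-transitive. We call it \emph{projective} if it is isomorphic to $(\proj^n(F),\pgl_{n+1}(F))$ for an algebraically closed field $F$ of rank $1$.
\end{definition}

\begin{problem}[{\cite[Problem~9]{BC08}}]
Show that every extremal permutation group of fMr is projective.
\end{problem}

The case $n=1$ follows from a theorem of Hrushovski, and the case $n=2$ is due to Alt\i nel and Wiscons \cite{AW18}. For general $n$, the same authors solved the problem assuming that $G$ is $2$-transitive and that a point stabilizer has a projective quotient with infinite classes \cite{AW17}. They later obtained the bound $t\le n+2$ for generically \emph{sharply} $t$-transitive groups under a hypothesis on the simple sections of a stabilizer \cite{AW24b}. Berkman and Borovik settled the affine case \cite{BB24}. The problem has also been solved in algebraically closed and differentially closed fields of characteristic $0$ \cite{FM25,FJM25}. Most recently, Karhum\"aki and Ramsey \cite{KR26} solved it in all algebraically closed fields and deduced it in general from the Algebraicity Conjecture. Our main result is unconditional.

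\begin{MainTheorem}\label{thm.A}
There is a constant $n_0$ such that every extremal permutation group $(X,G)$ of fMr with $\rk X\ge n_0$ is projective.
\end{MainTheorem}

Thus both extra hypotheses of \cite{AW17} can be dropped in all but finitely many ranks. The first can be dropped in every rank.

\begin{MainTheorem}\label{thm.B}
Let $(X,G)$ be an extremal permutation group of fMr, and let $x\in X$. Suppose that the action of $G_x$ on its generic orbit has a definable projective quotient with infinite classes. Then $(X,G)$ is projective.
\end{MainTheorem}

\begin{MainCorollary}\label{cor.C}
Let $(X,G)$ be a transitive, generically $t$-transitive permutation group of fMr with $\rk X=n\ge 1$. Then $t\le 12n+3$. If $n\ge n_0$, then $t\le n+2$; if in addition $G$ is connected and definably primitive, then $\rk G\le n(n+1)+\binom n2$.
\end{MainCorollary}

We have not tried to minimize $n_0$, and the proof makes it very large. The problem remains open for $3\le n<n_0$.

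The proof of Theorem~\ref{thm.A} studies how $\alt(m)$ acts on the stabilizer of $m$ generic points. The model is Wielandt's use of the Schreier conjecture to bound multiple transitivity. In our setting the idea goes back to \cite{BC08}, which also introduced the use of maximal $2$-tori along the chain of stabilizers, and it was developed in \cite{CDW23,AW24a,AW24b}. In \cite{AW24a} the group acted upon has no involutions, so its rank decomposes into weights. We have no such hypothesis. Instead we show that, at a suitable step of the chain, the acting involutions are \emph{isolated} in the sense of Glauberman, and that this is enough for the weight decomposition. The stabilizer has rank at most about $m^2/2$, so the weights that matter have multiplicity $1$. As a result, the only unknown simple groups that we must examine have rank at most $6$. We then show that the stabilizer of $n$ generic points is $\agl_1(F)^n$, which supplies coordinates.

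\section{Background}

Our references for groups of fMr are \cite{BN94,ABC08}. We work in a saturated structure. Groups, actions and homomorphisms are definable, except for $2$-subgroups and their normalizers. Actions are on the right. We write $d(Y)$ for the definable hull of $Y$ and $\sigma(G)$ for the solvable radical of $G$. A module is \emph{irreducible} if it is connected and has no proper nontrivial connected submodule. \emph{Large} means larger than a suitable absolute constant.

We freely use Zilber's indecomposability and field theorems, and the triviality of definable groups of automorphisms of infinite fields. If $G$ is connected and $\sigma(G)=1$, its socle is a finite direct product of simple groups and has trivial centralizer. A perfect group that centralizes the factors of a normal series of a group centralizes that group.

\begin{fact}[Hrushovski; {\cite[Theorem~11.98]{BN94}}]\label{fact.Hru}
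Let $(X,G)$ be transitive with $X$ of rank and degree $1$. Then either $G^\circ$ is abelian and regular, or $(X,G)$ is $(F,\agl_1(F))$ or $(\proj^1(F),\psl_2(F))$ for an algebraically closed field $F$. In particular, a simple group with a subgroup of corank $1$ is of the form $\psl_2(F)$.
\end{fact}

\begin{fact}[\cite{Fre18,Wis16,DW18}]\label{fact.small}
An infinite simple group of rank at most $3$ is of the form $\psl_2(F)$ and has rank $3$. A simple group of rank $4$ or $5$ has no subgroup of corank $2$.
\end{fact}

\begin{fact}[\cite{BC08}]\label{fact.BC}
Let $(X,G)$ be transitive.
\begin{enumerate}
\item If $G$ is generically $t$-transitive with $t\ge2$, then $X$ has degree $1$, and $(X,G^\circ)$ and its infinite quotients are transitive and generically $t$-transitive.
\item If $G$ is connected, only the identity fixes a generic subset of $X$ pointwise.
\item If $G$ is definably primitive, $\rk G$ is bounded by a function of $\rk X$.
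\end{enumerate}
\end{fact}

We say that a group has \emph{odd type} if it has no infinite elementary abelian $2$-subgroup; for us this includes degenerate type. A \emph{$2$-torus} is a divisible abelian $2$-group.

\begin{fact}[\cite{BN94,PW00,AB08,BBC07}]\label{fact.odd}
Let $B$ have odd type.
\begin{enumerate}
\item The Sylow $2$-subgroups of $B$ are conjugate, are finite extensions of $2$-tori of finite Pr\"ufer rank, and satisfy the normalizer condition. They meet normal subgroups in, and map in quotients onto, Sylow $2$-subgroups.
\item Let $T$ be a $2$-torus of $B$. Then $N_B(T)/C_B(T)$ is finite. If $B$ is connected, so is $C_B(T)$; if also $T$ is maximal, it is the only Sylow $2$-subgroup of $C_B(T)$.
\item For $c\in B$, the group $d(c)$ is the direct product of a divisible group and a finite cyclic group. Hence, for each $j$, we have $c\in d(c^{2^j})u$ for some $2$-element $u\in d(c)$.
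\end{enumerate}
\end{fact}

\begin{fact}[\cite{ABC08}]\label{fact.even}
If $G$ is connected, $\sigma(G)=1$, and $G$ does not have odd type, then $G$ has a normal subgroup that is a simple algebraic group over an algebraically closed field of characteristic $2$.
\end{fact}

\begin{fact}[\cite{BB24}]\label{fact.BB}
If a connected group acts by automorphisms, generically $k$-transitively, on a connected abelian group of rank $n\ge1$, then $k\le n$.
\end{fact}

\begin{fact}[\cite{CDW23}]\label{fact.CDW}
Let $m\ge10$, and let $V$ be a faithful irreducible $\alt(m)$-module with $\rk V<m$. Then $V$ is \emph{standard}: for some group $A$ of rank $1$, it is the quotient of $\{(a_i)\in A^m:\sum a_i=0\}$ by a group of constant vectors. Its rank is $m-1$ or $m-2$, and is $m-1$ if $V$ is divisible.
\end{fact}

In a standard module, $\rk[V,(1\,2)(3\,4)]=2$ and $\rk[V,\alt(m-1)]=m-2$. If $V$ is also divisible, then $S=C_V^\circ(\alt(m-1))$ has rank $1$, the quotient $V/S$ is irreducible for $\alt(m-1)$, and any $m-1$ conjugates of $S$ generate $V$.

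\begin{fact}[{\cite[Theorem~5.7A]{DM96}}]\label{fact.DM}
If $m$ is large and $\alt(m)$ is a section of $\gl_d(\mathbb F_p)$, then $d\ge m/2$.
\end{fact}

Let $(X,G)$ be transitive with $G$ connected and $\rk X=n$. For a connected $H\le G$, let $o(H)$ be the rank of the $H$-orbit of a generic point, and put
\[H^*=\{g\in G: yg\in yH\text{ for generic }y\in X\}.\]
This is a definable subgroup containing $H$, and $o(H^{*\circ})=o(H)$. Part (c) of the next lemma is from \cite[Section~2]{BC08}.

\begin{lemma}\label{lem.orbits}
Let $t$ be the degree of generic transitivity, let $x_1,\dots,x_t$ be in general position, and let $K=G^\circ_{x_1,\dots,x_t}$.
\begin{enumerate}
\item If $H_1\le H_2$ and $o(H_1)=o(H_2)$, then $H_1^*=H_2^*$.
\item If $G$ is definably primitive and $0<o(H)<n$, then $H^*$ is not normal.
\item We have $o(K)<n$. If $G$ is definably primitive, then $\rk K\le\binom{o(K)+1}2$.
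\item For $2\le k\le t$, the connected pointwise stabilizers of the $(k-1)$-subsets of $\{x_1,\dots,x_k\}$ generate $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A generic $H_2$-orbit has degree $1$, so it contains only one $H_1$-orbit of full rank. If $g\in H_2^*$ and $y$ is generic over $g$, then both $y$ and $yg$ lie in that orbit.

(b) A nontrivial connected normal subgroup is transitive.

(c) The first claim is the maximality of $t$. Let $B_k$ be the connected stabilizer of $k$ independent generic points, so $\rk B_k-\rk B_{k+1}=o(B_k)$. If $o(B_k)=o(B_{k+1})$, then by (a) the group $B_k^*$ is unchanged when one point is replaced by a new generic one. It is then independent of the points, hence normal. So for $k\ge t$ the numbers $o(B_k)$ decrease strictly until they reach $0$.

(d) The generated group contains $G^\circ_{x_1,\dots,x_k}$ and moves $(x_1,\dots,x_k)$ in an orbit of rank $kn$.
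\end{proof}

\section{Controlling the tori}

In Sections~\ref{sec.tori}--\ref{sec.step} all groups have odd type. In particular, a field whose additive group occurs as a section has characteristic different from $2$.\label{sec.tori}

\begin{definition}
For a $2$-torus $T$, take a composition series of $d(T)$ by connected subgroups, and let $\rho(T)$ be the sum of the ranks of the factors that contain a nontrivial $2$-torus. For a group $B$ with maximal $2$-torus $T$, put $\rho(B)=\rho(T)$.
\end{definition}

By Jordan--H\"older, $\rho$ is well defined, monotone, and additive in extensions, and $\rho(B)\le\rk B$. A connected subgroup of a product of multiplicative groups of fields of rank $1$ and characteristic not $2$ is the hull of its $2$-torus, and its rank equals its value of $\rho$. Part (a) below is a variant of \cite[Lemma~3.11]{BC08}.

\begin{lemma}\label{lem.rho}
Let $H$ be a connected abelian group with maximal $2$-torus $T$.
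\begin{enumerate}
\item Suppose $H$ lies in a connected group acting transitively on $Y$, and $H$ acts with finite kernel. Then $\rho(H_y)=0$ for some $y\in Y$. Hence $\rho(H)\le\rk yH\le\rk Y$.
\item A finite $2$-group $W$ of automorphisms of $H$ that is faithful on $T\neq 1$ is generated by $3\rho(H)-1$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The group $T$ is countable. By Fact~\ref{fact.BC}(b) and saturation, some $y$ is moved by every element of $T$ outside the kernel.

(b) If $W$ has no normal four-subgroup, it is cyclic, dihedral, semidihedral or quaternion, hence $2$-generated. Otherwise such a subgroup contains an involution $z$ that neither centralizes nor inverts $T$, and $|W:C_W(z)|\le2$. Put $H^\pm=(1\pm z)H$. The numbers $\rho(H^\pm)$ are positive and have sum $\rho(H)$. By induction, $C_W(z)$ is generated by $(3\rho(H^+)-1)+(3\rho(H^-)-1)$ elements.
\end{proof}

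Let $D_8$ be the dihedral group of order $8$. The quotient of $D_8^s$ by an abelian normal subgroup needs $s$ generators. So we have:
\begin{equation}\label{eq.D8}
\parbox{0.85\textwidth}{if a group has an abelian normal subgroup modulo which all subgroups are $k$-generated, and it has a section $D_8^s$, then $s\le k$.}
\end{equation}

\begin{proposition}\label{prop.linear}
If $G$ is connected, of odd type, transitive and generically $t$-transitive on a set of rank $n\ge1$, then $t\le12n+3$.
\end{proposition}
\begin{proof}
Let $P$ be a Sylow $2$-subgroup with maximal $2$-torus $T$. The group $P/T$ is faithful on $T$, so its subgroups are $3n$-generated by Lemma~\ref{lem.rho}. As $\sym(t)$ is a section of $G$, the group $P$ has a section $D_8^{\lfloor t/4\rfloor}$. Apply \eqref{eq.D8}.
\end{proof}

From now on $m$ is large. Given a homomorphism $\pi$ onto $\alt(m)$, a subgroup \emph{covers} if $\pi$ maps it onto $\alt(m)$. A \emph{minimal cover} is a subgroup $\Theta$ minimal with this property. Every proper normal subgroup of $\Theta$ lies in $\ker\pi$, so $\Theta$ is perfect. If $\Theta$ is finite, then $\Theta\cap\ker\pi$ is its Frattini subgroup and is nilpotent. A transitive action of $\Theta$ on fewer than $2m$ points is trivial or is the natural action on $m$ points.

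Consider a family of finite $p$-subgroups of $\Theta$ closed under subgroups and conjugation. A \emph{weight function} on it is a conjugation-invariant, order-reversing function $f$ to $\mathbb N$ such that $f(Q)<f(1)$ for $Q\ne1$, and
\begin{equation}\label{eq.Borel}
f(Q)-f(Z)=\sum_{Q\le H<Z,\ |Z:H|=p}\bigl(f(H)-f(Z)\bigr)
\end{equation}
whenever $Q\trianglelefteq Z$ with $Z/Q$ elementary abelian. The \emph{weights} of an elementary abelian group $Z$ are its hyperplanes $H$ with $f(H)>f(Z)$. By \eqref{eq.Borel} they intersect trivially. The next lemma adapts the Clifford theory of \cite{FT78}.

\begin{lemma}\label{lem.Clifford}
Let $\Theta$ be a minimal cover with a weight function $f$ such that $f(1)<2m$.
\begin{enumerate}
\item The family contains no group $Y$ of class $2$ such that $Y/Y'$ is elementary abelian and the commutator form has rank at least $m/3$ modulo every hyperplane of $Y'$.
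\item A noncentral normal subgroup of $\Theta$ in the family contains an elementary abelian normal subgroup $Z=[Z,\Theta]$ with exactly $m$ weights, which $\Theta$ permutes naturally. In particular, $f(1)\ge m$ in this case.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $Y_0$ be a weight of $Y'$, and let the form have rank $2a$ modulo $Y_0$. Choose an isotropic subspace of dimension $a$ meeting the radical trivially. Its preimage contains a subgroup $Z\ge Y'$ with $Z/Y_0$ elementary abelian and $|Z/Y'|\ge p^{a-1}$. There are $|Z/Y'|$ hyperplanes of $Z/Y_0$ not containing $Y'/Y_0$, and they are conjugate under $Y$. By \eqref{eq.Borel}, their equal contributions add up to $f(Y_0)-f(Y')>0$. So $f(1)\ge p^{a-1}\ge2m$, a contradiction.

(b) Let $Y$ be a minimal noncentral normal subgroup of $\Theta$ in the given one, and put $Q=Y\cap Z(\Theta)$. As $\Theta$ is perfect, $Y=[Y,\Theta]$ and $Y/Q$ is a nontrivial simple $\mathbb F_p\Theta$-module. Its dimension is at least $m/2$ by Fact~\ref{fact.DM}. Modulo $Y'$ we have $[y,\theta]^p=[y^p,\theta]=1$, so $Y/Y'$ is elementary abelian. A nonzero invariant form on $Y/Q$ is nondegenerate, so (a) gives $Y'=1$. Since $Y=[Y,\Theta]$, no hyperplane of $Y$ is invariant. There are fewer than $2m$ weights, so they form one natural orbit.
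\end{proof}

\begin{lemma}\label{lem.module}
Let a finite minimal cover $\Theta$ act nontrivially on an irreducible module $V$ with $\rk V<m$. Then $\Theta$ acts through $\alt(m)$, and $V$ is standard.
\end{lemma}
\begin{proof}
We may assume the action is faithful. If $V$ has exponent $p$, then $O_p(\Theta)$ centralizes an infinite subgroup and so is trivial. For all other $p$, the function $f(Q)=\rk C_V(Q)$ is a weight function on the $p$-subgroups. By Lemma~\ref{lem.Clifford}(b), the nilpotent group $\ker\pi$ is central. The double cover of $\alt(m)$ contains an extraspecial group of order $2^{1+2\lfloor m/4\rfloor}$, so Lemma~\ref{lem.Clifford}(a) excludes it. Now apply Fact~\ref{fact.CDW}.
\end{proof}

\begin{lemma}\label{lem.Frattini}
Let $\hat B$ map onto $\alt(m)$, and let $T_0\le T$ be $2$-tori of $\hat B$ with $T$ maximal. If $C_{\hat B}(T_0)$ covers, then either $C_{\hat B}(T)$ covers or $\rho(T)-\rho(T_0)\ge m-1$.
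\end{lemma}
\begin{proof}
By the Frattini argument, $N(T)\cap C(T_0)$ covers. Suppose $C(T)$ does not. Then the finite group $(N(T)\cap C(T_0))/C(T)$ contains a minimal cover. It is perfect and faithful on $T$, so it acts nontrivially on an irreducible section of $d(T)/d(T_0)$ containing a nontrivial $2$-torus. The composition factors of this section are isogenous, so its rank equals its value of $\rho$. It is divisible, so Lemma~\ref{lem.module} shows that this rank is at least $m-1$.
\end{proof}

\section{Isolating involutions}

\begin{definition}
Let $B=\hat B^\circ$. A $2$-element $s\in\hat B$ is \emph{isolated} if no $B$-conjugate $s'\ne s$ generates a $2$-group with $s$.
\end{definition}

An isolated element centralizes every $2$-subgroup of $B$ that it normalizes. The next proof follows the pattern of Alperin's fusion theorem.

\begin{lemma}\label{lem.isolated}
Let $P$ be a Sylow $2$-subgroup of $B=\hat B^\circ$, and assume $\hat B=BC_{\hat B}(P)$. Let $R$ be a Sylow $2$-subgroup of $C_{\hat B}(P)$. Then the isolated elements of $PR$ form a subgroup containing $R'$. Consequently, the isolated elements of any $2$-subgroup of $\hat B$ form a subgroup.
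\end{lemma}
\begin{proof}
The last claim follows from the first, since $PR$ is a Sylow $2$-subgroup of $\hat B$.

Call a $2$-subgroup $Q\le B$ \emph{centric} if $Z(Q)$ is a Sylow $2$-subgroup of $C_B(Q)$. For centric $Q\le P$, put $R_Q=Z(Q)R$ and $A_Q=N_B(Q)\cap N(R_Q)$. Then $R_Q$ is a Sylow $2$-subgroup of $C_B(Q)R$, so $N_B(Q)=A_QC_B(Q)$. Also $[A_Q,R_Q]\le B\cap R_Q=Z(Q)$, which is central in $R_Q$. Hence $A_Q$ centralizes $R'$.

Let $\Sigma$ be the subgroup of $R$ centralized by all the $A_Q$. It contains $R'$ and every isolated element of $PR$. We fix $s\in\Sigma$ and show that $s$ is isolated. We first prove:
\begin{equation}\label{eq.centric}
\parbox{0.85\textwidth}{if $s'\in s^B$ centralizes a centric subgroup $Q$, and $b\in N_B(Q)$ satisfies $s'^b\in s'Q$, then $s'^b=s'$.}
\end{equation}
As $P$ is Sylow in $C_B(s)$, we may conjugate so that $s'=s$ and $Q\le P$. Then $s^b=s^c=sz$ with $c\in C_B(Q)$ and $z\in Z(Q)$. Thus some $c^{2^j}$ centralizes $s$. The $2$-elements of $d(c)$ lie in $Z(Q)$, so $c$ centralizes $s$ by Fact~\ref{fact.odd}(c). This proves \eqref{eq.centric}.

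Call a nontrivial $2$-element $z\in C_B(s)$ \emph{bad} if $sz\in s^B$. Suppose $s$ normalizes, but does not centralize, a $2$-subgroup $U\le B$. Enlarge $U$ to $U\langle s\rangle\cap B$. The normalizer condition gives $u\in U\setminus C_U(s)$ normalizing $C_U(s)\langle s\rangle$. Then $[s,u]$ is bad and centralizes $C_U(s)$. In particular, if $s$ is not isolated, bad elements exist.

Choose a bad $z$ for which a Sylow $2$-subgroup $Q$ of $C_B(s,z)$ is as large as possible, comparing first the Pr\"ufer rank and then $|Q:Q^\circ|$. After conjugating in $C_B(s)$, we have $z\in Q=C_P(z)$. A maximum exists because $C_{P^\circ}(z)$ depends only on $zP^\circ$.

If $Q=P$, then $s$ and $sz$ both centralize $P$. By Sylow's theorem in $C_B(sz)$ they are conjugate under $N_B(P)$, contradicting \eqref{eq.centric}. So $Q_1=N_P(Q)>Q$. The group $Q_1\langle s\rangle$ normalizes some Sylow $2$-subgroup $U$ of $C_B(Q)$. By the previous paragraph and the choice of $z$, the element $s$ centralizes $UQ_1$. Then $UQ\le C_B(s,z)$, so $U\le Q$ and $Q$ is centric. Now \eqref{eq.centric}, applied to $s'=sz$, shows that $Q_1$ centralizes $z$. This contradicts $Q=C_P(z)$.
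\end{proof}

\begin{definition}
An automorphism $a$ of a group $J$ with $a^2=1$ is \emph{coprime} if $d([g,a])$ has no involutions for all $g\in J$.
\end{definition}

Coprimality passes to invariant sections, and a coprime automorphism inverts no nontrivial $2$-torus. So if $J$ is a direct product of simple groups, a coprime automorphism centralizes each factor of the form $\psl_2(F)$. Otherwise it would swap that factor with another or induce an inner involution on it.

An isolated element $s$ acts coprimely on every $s$-invariant subgroup $J\le B$ centralized by $s^2$. Indeed, for $g\in J$ it inverts $d([g,s])$ and centralizes its $2$-torsion. Hence $s^g=szw^2$, where $z^2=1$ and $w$ lies in a uniquely $2$-divisible subgroup of $d([g,s])$ complementing $\langle z\rangle$. Conjugating by $w^{-1}$ gives $sz\in s^B$, so $z=1$.

Let an elementary abelian $2$-group $E$ act coprimely on a connected group $J$. For a nontrivial character $\chi$ of $E$, put
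\[J_\chi=[C_J(\ker\chi),E],\qquad \mu_J(\chi)=\rk C_J(\ker\chi)-\rk C_J(E).\]
We call $\mu_J(\chi)$ the \emph{multiplicity} of $\chi$. Part (b) below is a Brauer--Wielandt formula; for groups without involutions, compare \cite{AW24a}.

\begin{lemma}\label{lem.weights}
In this situation the following hold.
\begin{enumerate}
\item $C_J(E)$ is connected, it maps onto the centralizer of $E$ in invariant quotients, and $J=C_J(E)[J,E]$. So multiplicities are additive in extensions.
\item $\rk J=\rk C_J(E)+\sum_\chi\mu_J(\chi)$.
\item Let $D\le J$ be invariant and $e\in E$. Then $\mu_D\le\mu_J$. If equality holds for all $\chi$ with $\chi(e)=-1$, then $[J,e]\le D$. In particular, $[J,e]=\langle J_\chi:\chi(e)=-1\rangle$.
\item If $\chi\ne\psi$ and $\mu_J(\chi\psi)=0$, then $[J_\chi,J_\psi]=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in $J\rtimes E$, and let $1\neq a\in E$. For $a_1,a_2\in a^J$, the element $a_1a_2$ has a unique square root $w$ in $d(a_1a_2)$, and $a_1^w=a_2$. Moreover $a_1w$ is the only element of $a^J$ conjugating $a_1$ to $a_2$; call it their \emph{midpoint}.

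(a) Taking $a_1=a$ gives a definable bijection $J\to C_J(a)\times a^J$. So both factors have degree $1$. If $[g,a]$ lies in a subgroup $N$, then so does its square root, and $g\in C_J(a)N$. Now induct on $|E|$.

(b) First let $E=\{1,a,b,c\}$. The fixed points of $b$ on $a^J$ form the set $a^{C_J(b)}$, by uniqueness of square roots, and similarly for $c$. Send $a_1\in a^J$ to the midpoint of $a_1$ and $a_1^b$. This maps $a^J$ onto $a^{C_J(b)}$. For $g\in C_J(b)$, the fiber over $a^g$ is the fixed set of $ba^g=c^g$, namely $a^{C_J(c)g}$. This proves (b) for four-groups, and also shows
\begin{equation}\label{eq.factor}
J=C_J(a)C_J(c)C_J(b).
\end{equation}
In general, apply this to a four-subgroup of $E$, and use induction in the centralizers of its involutions.

(c) If $\chi(e)=-1$, then $\mu_J(\chi)=\rk e^{C_J(\ker\chi)}$, so $\mu_D\le\mu_J$. Under the equality assumption, (b) shows that $e^D$ is generic in $e^J$. For any $e_1\in e^J$, the sets $e^D$ and $e^{De_1}$ therefore meet. So $e_1$ is the midpoint of two elements of $e^D$, and lies in $e^D$.

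(d) Passing to $C_J(\ker\chi\cap\ker\psi)$, we may assume $E=\{1,a,b,c\}$ with $\ker\chi=\langle a\rangle$, $\ker\psi=\langle b\rangle$ and $C_J(c)=C_J(E)$. By \eqref{eq.factor}, $J_\chi=[J,b]$ and $J_\psi=[J,a]$. So $J_\chi$ is a normal subgroup centralized by $a$, hence by $[J,a]$.
\end{proof}

\begin{lemma}\label{lem.triple}
Let a four-group $E$ act coprimely on a connected group $J$, with all three multiplicities equal to $1$. Suppose an automorphism of $J$ normalizes $E$ and permutes its involutions cyclically. Then the three groups $J_\chi$ commute pairwise.
\end{lemma}
\begin{proof}
We may assume $J=[J,E]$. In each definably characteristic section the three multiplicities agree.

Suppose $J$ is solvable. Then $J/J'$ carries all three multiplicities. So $J'$ is centralized by $E$, and hence by $J$. The group $J_\chi$ is generated by the commutators $[g,e]$ with $g\in C_J(\ker\chi)$ and $e\notin\ker\chi$. These are inverted by $e$, and each is the square of another. Let $u\in J_\chi$ and $v\in J_\psi$ be such generators, with $\chi\neq\psi$. The involution in $\ker\chi$ gives $[u,v]=[u,v]^{-1}$. So $[u,v^2]=1$, as required.

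Suppose instead that $S=J/\sigma(J)\ne1$. The group $E$ acts nontrivially on the socle, which therefore carries all three multiplicities and equals $S$. For distinct involutions $a,b\in E$, the group $C_S(a)$ acts transitively on the set $b^{C_S(a)}$ of rank and degree $1$, with point stabilizer $C_S(E)$. Conjugation by $b$ is a nontrivial permutation of this set commuting with $C_S(E)$. This rules out $\psl_2$ in Fact~\ref{fact.Hru}. So $C_S(E)$ acts on the set trivially or as the multiplicative group of a field of rank $1$.

The joint kernel of these three actions centralizes $[S,E]=S$, so it is trivial. Hence $\rk S=3+\rk C_S(E)\le6$. As $S=[S,E]$, no factor of $S$ is $\psl_2(F)$. Also $C_S(a)$ has corank $2$. By Fact~\ref{fact.small}, $S$ is simple of rank $6$, and so $C_S(E)=F_1^*\times F_2^*\times F_3^*$. The factor $F_1^*$ centralizes $C_S(E)$ and two of the groups $S_\chi$. Its centralizer therefore has corank $1$, contradicting Fact~\ref{fact.Hru}.
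\end{proof}

\section{Analyzing a single step}\label{sec.step}

We now study two consecutive terms $D<B$ of a chain of stabilizers, in the following abstract form.

\begin{setup}
Let $\hat B=B\Theta$ have odd type, with $B=\hat B^\circ$. Let $\pi\colon\hat B\to\alt(m)$ be onto, with $m$ large and $\Theta$ a minimal cover. Let $D\le B$ be connected and normalized by $\Theta$, with $\Theta^\circ\le D$. Assume that
\begin{itemize}
\item $\Theta$ centralizes a maximal $2$-torus $T_0$ of $D$ and acts faithfully on $B/D$;
\item $\rho(B)-\rho(D)\le m/100$, $\ \rk B/D\le1.1m$, and $\rk B\le0.55m^2$.
\end{itemize}
Put $r=\lfloor m/4\rfloor$.
\end{setup}

\begin{lemma}\label{lem.E}
The group $\Theta$ contains a direct product $E=E_1\times\dots\times E_r$ of four-groups, consisting of isolated elements, on which $N_\Theta(E)$ induces at least $C_3\wr\alt(r)$. If $\rk B/D<m$, then $E\not\le\ker\pi$.
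\end{lemma}
\begin{proof}
Let $P$ be a Sylow $2$-subgroup of $B$ containing $T_0$, and let $T=P^\circ$. By Lemma~\ref{lem.Frattini}, $C_{\hat B}(T)$ covers. By the Frattini argument in $C_{\hat B}(T)d(P)$, so does $C_{\hat B}(T)\cap N(d(P))$. This group centralizes $d(T)$. It also centralizes $d(P)/d(T)$, which is faithful on $T$. So its derived subgroup centralizes $P$. By minimality of $\Theta$ we get $\hat B=BC_{\hat B}(P)$, and Lemma~\ref{lem.isolated} applies.

Let $U$ be a Sylow $2$-subgroup of $\Theta$. We may choose $P$ and $R$ as in that lemma with $UT_0\le PR$. Then $C_U(T)\le TR$, so $C_U(T)'$ consists of isolated elements. The group $U/C_U(T)$ is faithful on $T/T_0$, so its subgroups need at most $3m/100$ generators by Lemma~\ref{lem.rho}(b). But $\pi(U)$ contains $D_8^{\lfloor m/6\rfloor}$. By \eqref{eq.D8}, some isolated element of $\Theta$ lies outside $\ker\pi$.

Let $\mathcal A$ be the image under $\pi$ of the set of isolated elements of $\Theta$. It is a normal subset of $\alt(m)$. Let $\bar U\le\alt(m)$ be a $2$-group, and let $U_1$ be a Sylow $2$-subgroup of its preimage in $\Theta$. By Sylow's theorem, each element of $\mathcal A\cap\bar U$ comes from an isolated element of $U_1$. So $\mathcal A\cap\bar U$ is a subgroup. Thus $\mathcal A$ contains an involution, say $(1\,2)(3\,4)g$, its conjugate $(1\,3)(2\,4)g$, and their product. It follows that $\mathcal A$ contains $\bar E=\bar E_1\times\dots\times\bar E_r$, the product of the Klein groups on $r$ disjoint $4$-sets.

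By Lemma~\ref{lem.weights}, $f(Q)=\rk C_B(Q)-\rk C_D(Q)$ is a weight function on the finite groups of isolated elements of $\Theta$. Here $f(1)=\rk B/D$.

Let $N$ be a Sylow $2$-subgroup of $\Theta\cap\ker\pi$. By the Frattini argument, $d(N)\trianglelefteq\Theta$. Also $N^\circ\le C_D(T_0)$, so $N^\circ\le T_0$ is central in $\Theta$. Hence $N$ is the set of $2$-elements of $d(N)$, it is normal in $\Theta$, and it is a union of finite normal subgroups of $\Theta$. Let $N_0$ be its subgroup of isolated elements. Every isolated element of $\Theta$ centralizes $N/N_0$, so $\Theta$ does too.

Suppose $N_0$ is not central in $\Theta$. By Lemma~\ref{lem.Clifford}(b), $\rk B/D\ge m$, and $N_0$ contains a nontrivial submodule $Z=[Z,\Theta]$ of the permutation module $\mathbb F_2^m$. Then $Z$ contains all vectors of even weight. Take the $E_i$ to be the groups of such vectors supported on $r$ disjoint triples.

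Suppose instead that $N_0$ is central, so that $N$ is central. Take $\bar U=\bar E$ above, and let $\hat E$ be the group of isolated elements of $U_1$. Then $\hat E/N_0\cong\bar E$. An element of $\Theta\cap\ker\pi$ normalizing $U_1$ acts on $\hat E$ with order at most $2$. By Fact~\ref{fact.odd}(c) it acts as an element of $N$, that is, trivially. So, by the Frattini argument, $C_3\wr\alt(r)\le N_{\alt(m)}(\bar E)$ acts on $\hat E$.

Let $E_i$ be the commutator of $\hat E$ with the $i$th copy of $C_3$. Each $E_i$ is a four-group or a quaternion group mapping onto $\bar E_i$. They commute pairwise, because the commutator pairing is $C_3^r$-invariant. If they were quaternion, they would share a center and generate an extraspecial group of order $2^{1+2r}$. This is excluded by Lemma~\ref{lem.Clifford}(a).
\end{proof}

Fix $E$ as in the lemma. The \emph{support} of a character $\chi$ of $E$ is $\{i:\chi|_{E_i}\ne1\}$. The $3^s\binom rs$ characters with support of size $s$ are conjugate under $N_\Theta(E)$, so they have equal multiplicities in any $\Theta$-invariant section of $B$. Since $18\binom r2>0.55m^2$, Lemma~\ref{lem.weights}(b) gives the following for such a section.
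\begin{equation}\label{eq.mult}
\parbox{0.85\textwidth}{The multiplicity is $0$ for $s\ge3$ and at most $1$ for $s=2$. If the section has rank at most $1.1m$, it is at most $1$ for $s=1$.}
\end{equation}

\begin{lemma}\label{lem.normal}
Every nontrivial connected $\Theta$-invariant section $J$ of $B$ has a nontrivial connected normal subgroup centralized by $E_3$.
\end{lemma}
\begin{proof}
We may assume $[J,E]\ne1$. If only supports of size $1$ occur, then $[J,E_1]$ will do, by Lemma~\ref{lem.weights}(c).

Otherwise, let $\alpha$ and $\beta$ have supports $\{1\}$ and $\{2\}$, so that $J_{\alpha\beta}\ne1$. Let $\psi$ have positive multiplicity and have $3$ in its support. If $\alpha\beta\psi$ has support of size at least $3$, then $[J_{\alpha\beta},J_\psi]=1$ by Lemma~\ref{lem.weights}(d). If not, then $\psi$ is $\alpha\gamma$ or $\beta\gamma$ with $\gamma$ of support $\{3\}$. Some element of $N_\Theta(E)$ permutes $\alpha,\beta,\gamma$ cyclically. So Lemma~\ref{lem.triple}, applied to $C_J(\ker\alpha\beta\cap\ker\alpha\gamma)$, again gives $[J_{\alpha\beta},J_\psi]=1$.

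Thus $J_{\alpha\beta}$ centralizes $[J,E_3]$. Since $J=[J,E_3]C_J(E_3)$, the normal closure of $J_{\alpha\beta}$ lies in $C_J(E_3)$.
\end{proof}

\begin{proposition}\label{prop.step}
There is a $D\Theta$-invariant abelian section $V=V_2/V_1$ of $B$, with $V_2\cap D\le V_1$, such that the following hold.
\begin{enumerate}
\item $\Theta$ acts on $V$ nontrivially and irreducibly through a finite group. Thus $\rk V\ge m-2$.
\item $D$ acts on $V$ through a group of rank at most $1$ that is abelian and commutes with $\Theta$.
\item If $B$ is faithful on $B/D$, then $\rho(B)\le\rk B/D-m+3$.
\item Suppose $\rk B/D<m$. If $J_1\le J_2\le B$ are connected and $\Theta$-invariant, and $\rk J_2/J_1<m/2$, then $[J_2,\Theta]\le J_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (d), note that $3r\ge m/2$, so $J_1$ and $J_2$ have the same multiplicities. By Lemma~\ref{lem.weights}(c), the kernel of $\Theta$ on $J_2/J_1$ contains $E$. It is normal and not contained in $\ker\pi$, so it is $\Theta$.

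Let $(N_i)$ be a maximal series of connected normal subgroups of $\hat B$. As $E$ is faithful on $B/D$, there is an $i$ for which $N_iD$ and $N_{i+1}D$ have different multiplicities. Then so do $D^\#=N_i(N_{i+1}\cap D)$ and $N_{i+1}$. The corank of $D^\#$ in $N_{i+1}$ is positive and at most $1.1m$.

Suppose $N_{i+1}/N_i$ is not abelian. Modulo a finite center, it is a direct product of $s$ simple groups permuted transitively by $\Theta$, and $E$ acts on it nontrivially. By Lemma~\ref{lem.normal}, $s>1$, so $s\ge m$. By coprimality the factors are not of the form $\psl_2(F)$. If the projections of $D^\#$ to the factors are proper, then $D^\#$ has corank at least $2s$ by Fact~\ref{fact.Hru}. If they are onto, then the image of $D^\#$ is a product of diagonal subgroups, each involving at least two factors, and the corank is at least $3s/2$. Both cases are impossible.

So $N_{i+1}/D^\#$ is abelian. Let $V=V_2/V_1$ be an irreducible $D\Theta$-section of it on which $E$ acts nontrivially, and let $\bar D$ be the group induced by $D$ on $V$. We claim that $V$ has a $D$-submodule of rank $1$.

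Apply Lemma~\ref{lem.normal} to the section $V\rtimes\bar D$ of $B$. The resulting normal subgroup has infinite intersection with $V$. So some irreducible $D$-submodule $W$ of $V$ is centralized by $E_3$. Now $V$ is an almost direct sum of some number $s$ of $\Theta$-conjugates of $W$, and every conjugate is isogenous to one of these. Hence $C^\circ_D(W)$ has at most $s$ conjugates under $\Theta$. If it has more than one, then $s\ge m$ and $\rk W=1$. If it has only one, then it centralizes $V$. As it contains $[D,E_3]$, the group $\bar D$ then commutes with $E_3$, and by conjugacy with $E$. In that case $V_\alpha$, for $\alpha$ with support of size $1$, is a $D$-submodule, of rank $1$ by \eqref{eq.mult}. This proves the claim.

Thus $V$ is the sum of the $\Theta$-conjugates of a $D$-submodule $W$ of rank $1$, and $\bar D$ embeds in a product of multiplicative groups of fields of rank $1$. So $\bar D$ is the image of $d(T_0)$ and commutes with $\Theta$. It is then faithful on $W$, which gives (b).

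Since $\Theta^\circ\le D$, the group induced by $\Theta$ on $V$ is perfect and central-by-finite, hence finite. The module $V$ is the sum of the $D$-conjugates of an irreducible $\Theta$-submodule. Each of these has rank at least $m-2$ by Lemma~\ref{lem.module}, so there is only one. This gives (a).

For (c), note that $\rho(V)=0$, since $V$ is generated by conjugates of a connected subgroup inverted by an element of $E$. Let $H$ be the hull of a maximal $2$-torus of $B$. By Lemma~\ref{lem.rho}(a) we may assume $\rho(H\cap D)=0$. The group $V_2D$ acts on $V_2D/V_1D$ as $V\rtimes\bar D$, and $\rho(V\rtimes\bar D)\le1$. Intersecting $H$ with $V_2D$, with the kernel of this action, and with $D$, we obtain
\[\rho(H)\le\rk(B/V_2D)+1+\rk(V_1D/D)=\rk B/D-\rk V+1.\qedhere\]
\end{proof}

\begin{corollary}\label{cor.trivial}
A finite minimal cover of $\alt(m)$ acts trivially on every connected group of odd type and rank at most $m/100$.
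\end{corollary}
\begin{proof}
Otherwise, factor out the kernel and apply Proposition~\ref{prop.step}(a) to the semidirect product, with $D=1$.
\end{proof}

\section{Recognizing the projective group}

Both theorems will be deduced from the following criterion, which holds in every characteristic.

\begin{proposition}\label{prop.recognition}
Let $(X,G)$ be extremal, with $G$ connected and $n=\rk X\ge3$. Let $x_1,\dots,x_{n+2}$ be in general position, with finite stabilizer. Assume the following.
\begin{enumerate}
\item $L=G^\circ_{x_1,\dots,x_n}$ acts on its generic orbit as $\prod_{i=1}^n\agl_1(F_i)$ acts on $\prod F_i$, for fields $F_i$ of rank $1$. We take $x_{n+1}$ as the origin, so that its stabilizer is $H=\prod F_i^*$.
\item A subgroup $\Theta\le G_{x_{n+2}}$ induces $\sym(n+1)$, or $\alt(n+1)$ with $n\ge5$, on $x_1,\dots,x_{n+1}$. It permutes in the same way subgroups $S_1,\dots,S_{n+1}$ of $H$, with $S_i=F_i^*$ for $i\le n$.
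\end{enumerate}
Then $(X,G)$ is projective.
\end{proposition}
\begin{proof}
Scale the coordinates so that $x_{n+2}=(1,\dots,1)$. The finite group $\Theta_{x_{n+1}}$ normalizes $L$ and $H$ and fixes $x_{n+2}$. So it permutes the $F_i$ by field isomorphisms, and the stabilizer of $F_i$ acts trivially on $F_i$. We may therefore identify the $F_i$ with one field $F$ in such a way that $\Theta_{x_{n+1}}$ permutes coordinates.

The group $\Theta_{x_1,x_{n+1}}$ centralizes $S_1$. Hence so does its normal closure in $\Theta_{x_1}$, which is all of $\Theta_{x_1}$. So the coordinate maps $\gamma_i\colon F^*\to S_i$, for $i\le n$, extend to a family $\gamma_1,\dots,\gamma_{n+1}$ permuted by $\Theta$. Each $\gamma_{n+1}(a)$ is centralized by $\Theta_{x_{n+1}}$, so it equals $\prod_{i\le n}\gamma_i(\psi(a))$ for some $\psi(a)\in F^*$. Applying an element of $\Theta$ that swaps $x_1$ and $x_{n+1}$ gives
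\[\gamma_1(a)=\gamma_{n+1}(\psi(a))\prod_{i=2}^n\gamma_i(\psi(a)).\]
The first two coordinates read $a=\psi(\psi(a))$ and $1=\psi(\psi(a))\psi(a)$. So $\psi(a)=a^{-1}$. Thus $H=(F^*)^{n+1}/F^*$, and $\Theta$ acts on $x_{n+2}H\subset F^n\subset\proj^n(F)$ by permuting homogeneous coordinates.

The elements of $G$ that agree generically on $F^n$ with a projective transformation form a definable subgroup. It contains $L$ and $\Theta$, so it is $G$ by Lemma~\ref{lem.orbits}(d). By Fact~\ref{fact.BC}(b) we obtain an embedding $G\to\pgl_{n+1}(F)$, which is onto because $\rk G=n(n+2)$. Finally, the generically defined equivariant bijection $\phi$ from $X$ to $\proj^n(F)$ extends to an isomorphism: send $y$ to $\phi(yg)g^{-1}$, for $g$ generic over $y$.
\end{proof}

\section{Analyzing the stabilizers}

\begin{setup}
Let $(X,G)$ be connected, definably primitive and of odd type, with $\rk X=n\geq 1$. Assume that its degree of generic transitivity $t$ is large and at least $n+2$. Fix $x_1,\dots,x_t$ in general position. Let $B_k=G^\circ_{x_1,\dots,x_k}$, and let $\hat B_k$ be the group of elements inducing even permutations on $\{x_1,\dots,x_k\}$. Choose maximal $2$-tori $T_k\le B_k$ with $T_{k+1}\le T_k$. Put
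\[K=B_t,\qquad M=B_{t-1},\qquad L=B_{t-2}.\]
\end{setup}

Note that $n$ is large by Proposition~\ref{prop.linear}. Since $\rho(G)\le n<t-1$, Lemma~\ref{lem.Frattini} shows that $C_{\hat B_t}(T_t)$ covers $\alt(t)$. Fix a minimal cover $\Theta_t$ inside it, and a minimal cover $\Theta\le\Theta_t\cap G_{x_t}$ of $\alt(t-1)$. We say that we are in the \emph{toral case} if $C_{\hat B_{t-1}}(T_{t-1})$ does not cover $\alt(t-1)$.

\begin{lemma}\label{lem.toral}
In the toral case, $t=n+2$ and $K=1$. The group $M=d(T_{t-1})$ is a standard module of rank $n$ for $\Theta\cong\alt(n+1)$. For $i\le n+1$, the group $S_i=C^\circ_M(\Theta_{x_i})$ fixes pointwise a set $Z_i$ of rank $n-1$ and degree $1$, and $\Theta$ permutes the $Z_i$ naturally.
\end{lemma}
\begin{proof}
Put $T=T_{t-1}$ and $H=d(T)$. Lemma~\ref{lem.Frattini} gives $\rho(T)-\rho(T_t)\ge t-2\ge n$. So $t=n+2$, $T_t=1$ and $\rho(H)=n$. By Lemma~\ref{lem.rho}(a), the abelian group $H$ has a generic orbit. It is therefore regular on that orbit, $\rk H=n$, and $C_G(H)=H$.

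By the Frattini argument, $N_{\hat B_{t-1}}(H)/H$ contains a minimal cover $\Gamma$. By Lemma~\ref{lem.module}, $\Gamma\cong\alt(n+1)$ and $H$ is standard. For now put $S_i=C^\circ_H(\Gamma_{x_i})$. The connected group $C=C_G(S_i)$ moves the points $x_j$, for $i\ne j\le n+1$, into one another. Let $Z_i$ be their $C$-orbit.

If $H$ acted trivially on $Z_i$, then the Frattini argument would show that the kernel of $C$ on $Z_i$ has finite index, which is absurd. As $H/S_i$ is irreducible for $\Gamma_{x_i}$, it follows that $H/S_i$ acts on $Z_i$ with finite kernel. So $\rk Z_i\ge n-1$ by Lemma~\ref{lem.rho}(a). Equality holds because $S_i$ fixes $Z_i$ pointwise.

Since $\rho(K)=0$, the group $S_i$ has no fixed point in the generic orbit $x_tM$. So $Z_i$ lies in its complement, which contains only finitely many types of rank $n-1$. Hence $M$ fixes the generic type of $Z_i$. Let $N_i\trianglelefteq M$ be the connected component of the group of elements fixing a generic subset of $Z_i$ pointwise. Then $(N_i\cap H)^\circ=S_i$, so $\rho(N_i)=1$.

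The group $J=N_3\cdots N_{n+1}K$ is proper in $M$, since $\rho(J)\le n-1$. It contains $S_3\cdots S_{n+1}$, so it has corank $1$. A point stabilizer in the group induced on $M/J$ is an image of $K$ and has no nontrivial $2$-torus. By Fact~\ref{fact.Hru}, the induced group is abelian. So $M'K$ is a proper subgroup of $M$. It is normal in $\hat B_{t-1}$ and cannot contain $H$, so it meets $H$ in a finite group. Thus $\rk M'K\le\rk M-n=\rk K$. Hence $K$ is normal in $M$, and $K=1$.

Now $M=H$, and $\Theta$ is finite and faithful on $H$. So we may take $\Gamma=\Theta$.
\end{proof}

\begin{lemma}\label{lem.nontoral}
Outside the toral case, $\rho(M)\le2$ and $\rk K\le6$, and $\Theta_t$ is finite and centralizes $K$. Moreover $M$ has a section $V=V_2/V_1$, with $V_2\cap K\le V_1$, that is a standard module for $\Theta$.
\end{lemma}
\begin{proof}
Let $k\le t-1$ be maximal with $\rho(B_k)-\rho(B_{k+1})\le t/200$. Since $\rho(G)<t$, we have $k\ge t-200$.

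We claim that $C_{\hat B_j}(T_j)$ covers $\alt(j)$ for $k<j\le t$. This is known for $j\ge t-1$. If $k<j<t-1$, then $\rho(B_{j+1})\ge\rho(M)>t/200$. So $\rho(B_j)-\rho(B_{j+1})<n-t/200<j-1$, and the claim follows from Lemma~\ref{lem.Frattini} by downward induction.

Choose a minimal cover of $\alt(k)$ in $\hat B_{k+1}$ that fixes $x_{k+1}$ and centralizes $T_{k+1}$. Lemma~\ref{lem.orbits}(c) gives $\rk B_k\le200n+\binom n2$. So the Setup of Section~\ref{sec.step} holds with $m=k$, $B=B_k$ and $D=B_{k+1}$. Proposition~\ref{prop.step}(c) yields $\rho(M)\le\rho(B_k)\le201\le t/200$. Hence $k=t-1$.

We may now apply Proposition~\ref{prop.step} to $M$, $K$ and $\Theta$. It gives $\rho(M)\le2$ and a section $V$, which is standard by Lemma~\ref{lem.module}. In particular $\rk V\ge n-1$. Put $M_1=V_2K$. If $M_1=M$, then $K$ has orbits of rank at most $1$ on $M/V_1K\cong V$, and so $o(K)\le2$.

Otherwise $\rk M/M_1=1$ and $\rk V=n-1$. Let $N$ be the connected kernel of $M$ on $M/M_1$. By Proposition~\ref{prop.step}(d), $[M,\Theta]\le N$, and so $o(N)=n-1$. By Fact~\ref{fact.Hru}, $K_0=(K\cap N)^\circ$ has corank at most $2$ in $K$.

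The group $M_1\Theta$ acts affinely on $M_1/V_1K\cong V$. For $g\in M$, the perfect group $\Theta^g$ satisfies $N\Theta^g=N\Theta$. By Proposition~\ref{prop.step}(b), it has the same linear part as $\Theta$. It normalizes $K_0^g$, so $K_0^g$ induces either all translations of $V$ or only finitely many. Therefore $o(K_0)=n-1$ or $o(K_0)\le1$. In the first case $K^*=K_0^*=N^*$ is normalized by $\Theta_t$ and by $M$, hence by $G$, contradicting Lemma~\ref{lem.orbits}(b).

So in all cases $o(K)\le3$, and $\rk K\le6$ by Lemma~\ref{lem.orbits}(c). By Proposition~\ref{prop.step}(d), $\Theta$ centralizes $K$. The normal subgroup $C_{\Theta_t}(K)$ is then all of $\Theta_t$. As $\Theta_t^\circ\le K$, the perfect group $\Theta_t$ is central-by-finite, hence finite.
\end{proof}

In both cases, then, $\rk K\le6$, the group $\Theta_t$ is finite and centralizes $K$, and $M$ has a standard section $V$ of rank at least $n-1$. In the toral case $V=M$.

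Let $\Delta$ and $\Delta_0\le\Delta$ be the last terms of the derived series of the pointwise stabilizers of $\{x_{t-1},x_t\}$ in $\Theta_t$ and in $\Theta$, respectively. Both are perfect and map onto $\alt(t-2)$ with nilpotent kernel. So every proper normal subgroup of $\Delta$ lies in that kernel, and $\Delta$ acts trivially on any set of fewer than $t-2$ points.

Fix $\theta\in\Theta_t$ inducing $(4\ 5)(t{-}1\ \,t)$. It normalizes $L$ and $\Delta$. The group $M^\theta$ is conjugate to $M$ in $L$, and $\rk L=2\rk M-\rk(M\cap M^\theta)$. So $MM^\theta$ is generic in $L$.

\begin{lemma}\label{lem.solvable}
The group $R=[L,\Delta]$ is solvable, and $R=[R,\Delta]$.
\end{lemma}
\begin{proof}
Let $e\in\Delta_0$ induce $(1\,2)(3\,4)$. Then $\rk C_M(e)\ge\rk V-2\ge n-3$, so $C_M(e)$ has corank at most $9$ in $M$. Put $c=[e,e^\theta]\in\Delta$. It has nontrivial image in $\alt(t-2)$. It is a product of two $\Delta$-conjugates of $e^{\pm1}$, and also of two $\Delta$-conjugates of $(e^\theta)^{\pm1}$. So its centralizers in $M$ and in $M^\theta$ have corank at most $18$. Hence $C_L(c)$ has corank at most $36$ in $L$.

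The socle of $L/\sigma(L)$ has at most $(2n+6)/3<t-2$ simple factors, so $\Delta$ normalizes each of them. Suppose $\Delta$ acts nontrivially on a factor $S$. Then so does $c$, and $S$ has a proper subgroup of corank at most $36$. By Fact~\ref{fact.BC}(c), $\rk S$ is bounded by an absolute constant. By Corollary~\ref{cor.trivial}, a minimal cover in $\Delta$ centralizes $S$. Then so does $\Delta$, a contradiction.

So $\Delta$ centralizes the socle, and therefore $L/\sigma(L)$. Thus $R$ is solvable. The group $R\Delta$ is generated by conjugates of $\Delta$, so it is perfect. Its solvable quotient $R\Delta/[R,\Delta]\Delta$ is then trivial, and $R=[R,\Delta]$ by connectedness.
\end{proof}

\begin{lemma}\label{lem.notnilpotent}
The group $R$ is not nilpotent.
\end{lemma}
\begin{proof}
Suppose it is. Then the maximal $2$-torus of $R$ is central in $L$, and so meets $M$ trivially. In the toral case $[M,\Delta_0]$ contains a nontrivial $2$-torus. So we are outside that case. Let $O=x_{t-1}L$.

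Suppose $R$ is transitive on $O$. Then $O$ maps onto the nontrivial abelian group $Y=R/R'R_{x_{t-1}}$, on which $M\Delta$ acts by automorphisms. The actions of $M$ and $\Delta$ on $Y$ commute, because $[M,\Delta]\le R$. Also $\Delta$ fixes the image of $x_t$, whose $M$-orbit is generic in $Y$. So $\Delta$ centralizes $Y$, contradicting $R=[R,\Delta]$.

Thus $o(R)\le n-1$. On the other hand $[M,\Delta_0]\le R$, and
\[o([M,\Delta_0])\ge\rk[V,\Delta_0]=t-3\ge n-1.\]
So $R^*=[M,\Delta_0]^*$, and $O/R$ has rank $1$. By generic $2$-transitivity, $L$ acts on $O/R$ as $\agl_1(F)$ or $\psl_2(F)$. Since $MM^\theta$ is generic in $L$, the group $M$ maps onto a full point stabilizer. Hence $M$ has a quotient $M/M_0\cong F^*$.

The quotient of $M$ by the intersection of the $\Theta$-conjugates of $M_0$ embeds in a power of $F^*$. Its rank is therefore at most $\rho(M)\le2$. By Corollary~\ref{cor.trivial}, $[M,\Theta]\le M_0$.

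If $K\le M_0$, then $o([M,\Theta])=n-1$. So $R^*=[M,\Theta]^*$ is normalized by $L$ and by $\Theta$, hence by $G$. This contradicts Lemma~\ref{lem.orbits}(b).

So $K$ acts nontrivially on $O/R$, while fixing the distinct images of $x_{t-1}$ and $x_t$. Then $L$ acts as $\psl_2(F)$, and $K$ acts as a maximal torus. By Fact~\ref{fact.Hru}, $\theta$ acts on $O/R$ as an element of $\psl_2(F)$. It swaps the two fixed points of the torus, and so inverts the torus. But $\theta$ centralizes $K$.
\end{proof}

\begin{lemma}\label{lem.L}
We are in the toral case, and $L$ acts on its generic orbit as $\prod_{i=1}^n\agl_1(F_i)$, for fields $F_i$ of rank $1$.
\end{lemma}
\begin{proof}
Take a maximal series of connected $L\Delta$-invariant subgroups of $R$. By the last two lemmas, its factors are abelian and $R$ acts nontrivially on one of them, say $Y=Y_2/Y_1$. By the field theorem, $Y$ is a direct sum of $s$ homogeneous $R$-components. Each is a vector space over a field on which $R$ acts by multiplication. The group $L$ fixes each component, and $\Delta$ permutes them transitively.

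If $s=1$, then $\Delta$ acts trivially on the field, and $R=[R,\Delta]$ centralizes $Y$. So $s\ge t-2\ge n$. Also $\Delta$ acts nontrivially on the abelian group $R/C_R(Y)$. That group has rank at least $t-4\ge n-2$, by Lemma~\ref{lem.module} applied to a minimal cover in $\Delta$. As $\rk L\le2n+6$, we get $\rk Y\le n+8<2s$. So the components are fields $F_i$ of rank $1$, and $L/C_L(Y)\le\prod F_i^*$.

The group $M$ maps onto this abelian quotient, because $L$ is generated by two conjugates of $M$. So $\rho(M)\ge n-2$, and we are in the toral case by Lemma~\ref{lem.nontoral}.

Now $M$ is abelian and $C_Y(M)=1$, so $M\cap Y_2\le Y_1$. Therefore
\[2n=\rk L\ge\rk Y_2M=s+n+\rk Y_1-\rk(Y_1\cap M).\]
Hence $s=n$, $L=Y_2M$ and $Y_1\le M$. As $Y_1$ is normal in $L$ and fixes $x_{n+1}$, it is trivial. So $Y$ is an abelian normal subgroup of $L$, regular on the generic orbit. The stabilizer $M$ is faithful on $Y$ and has rank $n$, so $M=\prod F_i^*$.
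\end{proof}

\begin{proposition}\label{prop.odd}
In the present Setup, $(X,G)$ is projective.
\end{proposition}
\begin{proof}
We check condition (b) of Proposition~\ref{prop.recognition} for the groups $S_i$ of Lemma~\ref{lem.toral}. Let $O=\prod F_i$ be the generic orbit of $L$. The group $\Theta_{x_{n+1}}\cong\alt(n)$ is faithful on $M$, so it permutes the $F_i$ nontrivially, hence naturally. Number the $F_i$ accordingly.

A nontrivial connected subgroup of $M$ whose fixed set in $O$ has rank $n-1$ is one of the $F_j^*$. If this holds for $S_1$, then $S_1=F_1^*$ by invariance under $\Theta_{x_1,x_{n+1}}$, and we are done. It does not hold for $S_{n+1}$, which is invariant under $\Theta_{x_{n+1}}$.

Suppose it fails for $S_1$ too. Then $Z_1$ and $Z_{n+1}$ lie generically outside $O$. As $X\setminus O$ has rank at most $n-1$, the group $L$ fixes their generic types $z_1$ and $z_{n+1}$. Let $M_j$ be the connected stabilizer of all the $x_i$ except $x_j$. Then $M_{n+1}$ and $M_{n+2}$ lie in $L$, so they fix $z_1$. Conjugating by $\Theta_{x_1}$, we see that $M_j$ fixes $z_1$ for all $j\ge2$. Since $M_{n+1}$ fixes $z_{n+1}$, conjugating by $\Theta$ shows that $M_1$ also fixes $z_1$. By Lemma~\ref{lem.orbits}(d), $G$ fixes the nongeneric type $z_1$, contradicting transitivity.
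\end{proof}

\section{Proof of the main results}

We first treat the primitive groups that do not have odd type.

\begin{proposition}\label{prop.even}
Let $(X,G)$ be connected, definably primitive and not of odd type, with $\rk X=n$ and degree of generic transitivity $t$. Then $t\le4n$. If $t$ is large and $t\ge n+2$, then $(X,G)$ is projective.
\end{proposition}
\begin{proof}
If $\sigma(G)\ne1$, then $G$ has a regular abelian normal subgroup, and $t\le n+1$ by Fact~\ref{fact.BB}. Otherwise Fact~\ref{fact.even} gives a normal simple algebraic subgroup $S$ over a field $F$ of characteristic $2$, and $G=S\times C_G(S)$. If $C_G(S)\ne1$, then both factors are regular and $t\le2$. So assume $G=S$.

Let $\ell$ be the Lie rank and $f=\rk F$. Algebraic tori over $F$ have no nontrivial torsion-free definable subgroups \cite{Wag01}. So $f\ell\le n$ by \cite[Lemma~3.11]{BC08}. As $tn\le f\dim G$, we get $t\le\dim G/\ell\le4\ell\le4n$.

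Now let $t\ge n+2$ be large, so that $\ell$ is large and $G$ is classical. By maximality, $G_x$ is Zariski closed or dense. If it is dense, then $G_x^\circ$ has trivial radical and has a dense simple normal subgroup $S_1$. In positive characteristic, a simple definable subgroup of $\gl_k(F)$ is definably isomorphic to an algebraic group over $F$ \cite{Poi01}. By \cite[Theorem~A]{BT73}, the dense embedding $S_1\to G$ is a field embedding followed by an isogeny. So $S_1$ has the same dimension, and hence the same rank, as $G$. This is absurd.

So $G_x$ is closed, and we could finish by quoting \cite{KR26}. For large $\ell$ one can also argue directly. The codimension $d$ of $G_x$ satisfies $d(d+2)\le dt\le\dim G$. In types $B$, $C$, $D$, a proper closed subgroup has codimension at least $2\ell-2$. In type $A$ it has codimension at least $\ell$, with equality only for stabilizers of points and hyperplanes. So $(X,G)\cong(\proj^\ell(F),\pgl_{\ell+1}(F))$. Then $f\ell+2=n+2\le t=\ell+2$, so $f=1$.
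\end{proof}

We make two reductions. First, if $n\ge2$ and $(X,G^\circ)$ is projective, then $G$ acts by collineations. It induces a definable group of field automorphisms, which is trivial, so $G=G^\circ$. By Fact~\ref{fact.BC}(a) we may thus assume that $G$ is connected in both theorems.

Second, a connected, transitive, generically $2$-transitive group has an infinite definably primitive quotient. Indeed, let $P\ge G_x$ be a proper subgroup of maximal rank. Generic $2$-transitivity on $G/P$ shows that $P^\circ$ is not normal. So $N_G(P^\circ)$ is a maximal definable subgroup.

\begin{proof}[Proof of Theorem~\ref{thm.A}]
Let $n=\rk X$ be large, and let $(\bar X,\bar G)$ be an infinite definably primitive quotient. Its degree of generic transitivity is at least $n+2\ge\rk\bar X+2$. So it is projective, by Propositions~\ref{prop.odd} and~\ref{prop.even}. Its degree of generic transitivity is then $\rk\bar X+2$, whence $\rk\bar X=n$.

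Thus $X\to\bar X$ has finite fibers, and the kernel $Z$ of $G\to\bar G$ is finite and central. Point stabilizers in $\bar G$ are connected, so the fibers are the $Z$-orbits. Let $z\in Z$, and let $x_1,\dots,x_{n+2}$ be independent generic points. Some $g\in G$ fixes $x_1,\dots,x_{n+1}$ and sends $x_{n+2}$ to $x_{n+2}z$. Its image in $\bar G$ fixes a projective frame, so $g\in Z$. A central element with a fixed point is trivial, so $g=1$ and then $z=1$. Hence $(X,G)=(\bar X,\bar G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
By Fact~\ref{fact.Hru} and \cite{AW18}, we may assume $n=\rk X\ge3$. Let $x_1,\dots,x_{n+2}$ be in general position. Let $\proj_i$ be the given quotient, transported to $x_i$. It has rank less than $n$, and $G_{x_i}$ is generically $(n+1)$-transitive on it. So $\proj_i\cong\proj^{n-1}(F)$. Let $N_i$ be the connected kernel of $G_{x_i}$ on $\proj_i$. It is nontrivial because $\rk G_{x_i}>n^2-1$, and so $o(N_i)=1$.

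We claim that $N_1\cap N_2$ is finite. If not, then $N_1^*=N_2^*$ by Lemma~\ref{lem.orbits}(a). This group is normalized by $G_{x_1}$ and $G_{x_2}$, hence by $G$. Let $\bar G$ be the group induced on the set of orbits of its connected component, and write $\bar G_1$, $\bar G_{12}$, and so on for the connected stabilizers of the images of the $x_i$. Modulo a finite center, $\bar G_1$ is $\pgl_n(F)$, and $\bar G_{12}$ and $\bar G_{123}$ are the stabilizers of one and of two points of $\proj_1$.

Let $U_{ij}$ be the connected component of the intersection of $\bar G_{123}$ with the Fitting subgroup of $\bar G_{ij}$. Inspection of $\pgl_n(F)$ shows that $\bar G_{123}$ has exactly two minimal nontrivial connected normal subgroups, namely $U_{12}$ and $U_{13}$. But $\bar G$ induces $\sym(3)$ on the three points, so $U_{23}$ is a third. This proves the claim.

Let $H=G^\circ_{x_1,\dots,x_{n+1}}$ and $L=G^\circ_{x_1,\dots,x_n}$. On each of $\proj_1$ and $\proj_2$, the group $H$ acts as a maximal torus, and $L$ acts as $\agl_1(F)^{n-1}$. The joint kernel is finite by the claim. So $H$ is abelian. It is therefore regular on its generic orbit and self-centralizing, and $G_{x_1,\dots,x_{n+2}}$ is finite. The center of $L$ lies in $H$ and so is trivial. Hence $L$ embeds in $\agl_1(F)^{2n-2}$.

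It follows that $L'$ is a direct sum of nontrivial simple $H$-modules $F_i$ of rank $1$. Since $L$ is generated by two conjugates of $H$, we have $L=L'\rtimes H$. So $L'$ has rank $n$ and is regular on the generic orbit of $L$. The group $H$ has rank $n$ and is faithful on $L'$, so $L=\prod_{i=1}^n\agl_1(F_i)$.

For $i\le n+1$ put $S_i=(H\cap N_i)^\circ$. These are distinct groups of rank $1$. For $i\le n$, the group $L\cap N_i$ has rank $2$ and contains $[L',S_i]\rtimes S_i$. So $S_i$ acts nontrivially on only one $F_j$, and after renumbering $S_i=F_i^*$. Now apply Proposition~\ref{prop.recognition}, taking for $\Theta$ the stabilizer of $x_{n+2}$ and of the set $\{x_1,\dots,x_{n+1}\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.C}]
For the first bound, we may assume $t\ge2$. Pass to an infinite definably primitive quotient of $(X,G^\circ)$, and apply Propositions~\ref{prop.linear} and~\ref{prop.even}. The second bound follows from Theorem~\ref{thm.A}. For the third, either $\rk G=n(n+2)$, or the degree of generic transitivity is at most $n+1$ and Lemma~\ref{lem.orbits}(c) applies.
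\end{proof}

\begin{thebibliography}{AW24b}

\bibitem[AB08]{AB08} T.~Alt\i nel and J.~Burdges, \emph{On analogies between algebraic groups and groups of finite Morley rank}, J. London Math. Soc. 78 (2008).

\bibitem[ABC08]{ABC08} T.~Alt\i nel, A.~Borovik and G.~Cherlin, \emph{Simple groups of finite Morley rank}, Amer. Math. Soc., 2008.

\bibitem[AW17]{AW17} T.~Alt\i nel and J.~Wiscons, \emph{Towards the recognition of $\pgl_n$ via a high degree of generic transitivity}, arXiv:1710.00445.

\bibitem[AW18]{AW18} T.~Alt\i nel and J.~Wiscons, \emph{Recognizing $\pgl_3$ via generic $4$-transitivity}, J. Eur. Math. Soc. 20 (2018).

\bibitem[AW24a]{AW24a} T.~Alt\i nel and J.~Wiscons, \emph{Actions of $\alt(n)$ on groups of finite Morley rank without involutions}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem[AW24b]{AW24b} T.~Alt\i nel and J.~Wiscons, \emph{Bounding the degree of generic sharp transitivity}, preprint, 2024.

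\bibitem[BB24]{BB24} A.~Berkman and A.~Borovik, \emph{Groups acting generically multiply transitively on solvable groups}, arXiv:2402.06987; \emph{Primitive permutation groups of finite Morley rank and affine type}, arXiv:2405.07307.

\bibitem[BT73]{BT73} A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973).

\bibitem[BBC07]{BBC07} A.~Borovik, J.~Burdges and G.~Cherlin, \emph{Involutions in groups of finite Morley rank of degenerate type}, Selecta Math. 13 (2007).

\bibitem[BC08]{BC08} A.~Borovik and G.~Cherlin, \emph{Permutation groups of finite Morley rank}, in Model theory with applications to algebra and analysis, Vol.~2, Cambridge Univ. Press, 2008.

\bibitem[BN94]{BN94} A.~Borovik and A.~Nesin, \emph{Groups of finite Morley rank}, Oxford Univ. Press, 1994.

\bibitem[CDW23]{CDW23} L.~J.~Corredor, A.~Deloro and J.~Wiscons, \emph{$\sym(n)$- and $\alt(n)$-modules with an additive dimension}, J. Algebra (2023); arXiv:2111.11498.

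\bibitem[DW18]{DW18} A.~Deloro and J.~Wiscons, \emph{Simple groups of Morley rank $5$ are bad}, J. Symb. Log. 83 (2018).

\bibitem[DM96]{DM96} J.~Dixon and B.~Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem[FT78]{FT78} W.~Feit and J.~Tits, \emph{Projective representations of minimum degree of group extensions}, Canad. J. Math. 30 (1978).

\bibitem[Fre18]{Fre18} O.~Fr\'econ, \emph{Simple groups of Morley rank $3$ are algebraic}, J. Amer. Math. Soc. 31 (2018).

\bibitem[FJM25]{FJM25} J.~Freitag, L.~Jimenez and R.~Moosa, \emph{Finite-dimensional differential-algebraic permutation groups}, J. Inst. Math. Jussieu 24 (2025).

\bibitem[FM25]{FM25} J.~Freitag and R.~Moosa, \emph{Bounding nonminimality and a conjecture of Borovik--Cherlin}, J. Eur. Math. Soc. 27 (2025).

\bibitem[KR26]{KR26} U.~Karhum\"aki and N.~Ramsey, \emph{The Borovik--Cherlin conjecture holds in ACF}, arXiv:2609.02198.

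\bibitem[Poi01]{Poi01} B.~Poizat, \emph{Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner}, J. Symb. Log. 66 (2001).

\bibitem[PW00]{PW00} B.~Poizat and F.~Wagner, \emph{Liftez les Sylows!}, J. Symb. Log. 65 (2000).

\bibitem[Wag01]{Wag01} F.~Wagner, \emph{Fields of finite Morley rank}, J. Symb. Log. 66 (2001).

\bibitem[Wis16]{Wis16} J.~Wiscons, \emph{Groups of Morley rank $4$}, J. Symb. Log. 81 (2016).

\end{thebibliography}
\end{document}
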